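\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thm-restate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{{\sf OPT}}
\newcommand{\cut}{{\sf cut}}
\newcommand{\hyp}{{\sf NP}\not\subseteq{\sf SUBEXP}}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{On the Optimality of $\sqrt{\log n}$ for Vertex Separators, Treewidth\\
and Sparsest Cut in Directed and Polymatroidal Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chekuri and Louis \cite{CL24} gave an $O(\sqrt{\log n})$-approximation for
sparsest cut in polymatroidal networks, a model that contains
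vertex-capacitated graphs, hypergraphs and directed graphs. We show that the
exponent $1/2$ is optimal in each of these three special cases, unless NP has
subexponential time algorithms. Under this assumption we obtain three results
for every $\e>0$. First, sparsest cut in these models, balanced vertex
separator and treewidth have no $(\log n)^{1/2-\e}$-approximation. Second, the
exponent of $\log r$ in the $O(\sqrt{\opt\log r})$ bound for conductance cannot
be lowered. Third, odd cycle transversal and Min 2CNF Deletion have no
$(\log n)^{1/2-\e}$-approximation, and vertex cover has no
$(2-(\log n)^{-1/2+\e})$-approximation. For uniform sparsest cut and treewidth,
earlier work ruled out only constant factors. The proofs rest on one
combinatorial construction, applied twice, starting from the hardness of
bipartite expansion due to Khot and Saket \cite{KS16}.
\end{abstract}

\tableofcontents

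\section{Introduction}

Arora, Rao and Vazirani \cite{ARV09} approximated the uniform sparsest cut of a
graph within $O(\sqrt{\log n})$. Their method gives the same ratio for vertex
separators and treewidth \cite{FHL08}, directed graphs and Min 2CNF Deletion
\cite{ACMM05}, hypergraphs \cite{LM16}, polymatroidal hypergraphs \cite{COT23}
and polymatroidal networks \cite{CL24}. It also gives the ratio
$2-\Omega(1/\sqrt{\log n})$ for vertex cover \cite{Kar09}. None of these bounds
has been improved, and a basic question is whether $\sqrt{\log n}$ comes from
the method or from the problems. For every problem just listed except the
original one, with undirected edge capacities, we show that it comes from the
problem, up to an arbitrarily small change in the exponent.

\paragraph{Polymatroidal networks:}
In an undirected polymatroidal network \cite{CKRV15}, each vertex $v$ of a graph
$G=(V,E)$ carries a monotone submodular function $\rho_v$ on its incident
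edges, with $\rho_v(\emptyset)=0$. To evaluate $S\subseteq V$, we charge each
edge leaving $S$ to one of its ends and pay
$\sum_v\rho_v(\text{edges charged to }v)$. The least possible payment is
$\cut(S)$. In a directed network each vertex has one function for its incoming
arcs and one for its outgoing arcs.

We need only \emph{unit vertex capacities}, meaning that $\rho_v(F)=1$ for all
$F\neq\emptyset$. Then $\cut(S)$ is the size of a smallest vertex cover of the
edges leaving $S$. Bidirecting the edges gives a directed network with the same
cut values, whose symmetric conductance is the conductance of the undirected
network \cite{CL24}. Our lower bounds therefore hold for directed networks too.

\paragraph{Cut and partitioning problems:}
In a hypergraph, $\cut(S)$ counts the hyperedges meeting both $S$ and
$V\setminus S$. In a capacitated directed graph it is the capacity of the arcs
leaving $S$.

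\begin{definition}[Sparsest cut and conductance]
The uniform \emph{sparsest cut} problem is to minimize
$\cut(S)/(|S|\,|V\setminus S|)$. In an undirected polymatroidal network, let
${\sf vol}(S)=\sum_{v\in S}\rho_v(\text{edges at }v)$. The \emph{conductance}
of $S$ is $\cut(S)/\min\{{\sf vol}(S),{\sf vol}(V\setminus S)\}$, and $\phi_G$
is its minimum over $S$.
\end{definition}

The \emph{vertex expansion} of a graph is the minimum of
$|N(S)\setminus S|/|S|$ over $0<|S|\le |V|/2$. A \emph{balanced vertex
separator} is a vertex set whose deletion leaves components of size at most
$|V|/2$. An \emph{odd cycle transversal} is a vertex set whose deletion leaves
a bipartite graph. \emph{Min 2CNF Deletion} asks for an assignment that
violates the fewest clauses of a 2CNF formula, where clauses may be repeated.

\begin{definition}[Fragile and joined graphs]
A graph $G$ on $n$ vertices is \emph{$\sigma$-fragile} if it has a set $C$ of
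at most $\sigma n$ vertices such that every component of $G-C$ has at most
$\sigma n$ vertices. It is \emph{$\sigma$-joined} if there is an edge between
any two disjoint sets of at least $\sigma n$ vertices each.
\end{definition}

\subsection{Our results}

Throughout, $\e\in(0,1/2)$ is an arbitrary constant and $n$ is the number of
vertices or variables. Let
${\sf SUBEXP}=\bigcap_{\lambda>0}{\sf DTIME}(2^{M^\lambda})$, where $M$ is the
input length. The assumption $\hyp$ is implied by the Exponential Time
Hypothesis. Our main theorem, proved in Section~\ref{sec:amplify}, is the
following.

\begin{restatable}{theorem}{thmgap}\label{thm:gap}
For every $\lambda>0$ there is a deterministic algorithm that maps a SAT
instance of size $M$, in time $2^{O(M^\lambda)}$, to a simple graph $G$ on $n$
vertices with the following properties for $\sigma=(\log n)^{-1/2+\e}$. If the
instance is satisfiable then $G$ is $\sigma$-fragile. Otherwise $G$ is
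$\sigma$-joined.
\end{restatable}

In Section~\ref{sec:cuts} we derive lower bounds whose exponent matches the
algorithms of \cite{CL24,LM16,ACMM05,FHL08}.

\begin{restatable}{theorem}{thmcuts}\label{thm:cuts}
If $\hyp$, then none of the following has a polynomial time
$(\log n)^{1/2-\e}$-approximation.
\begin{enumerate}
\item Uniform sparsest cut in polymatroidal networks with unit vertex
capacities, in unweighted hypergraphs, or in capacitated directed graphs.
\item Vertex expansion, or conductance in polymatroidal networks.
\item Treewidth, or minimum balanced vertex separator. The latter holds even if
the algorithm may leave components of size up to $0.9n$.
\end{enumerate}
\end{restatable}

The second algorithm of \cite{CL24} finds a set of conductance
$O(\sqrt{\phi_G\log r})$ in a network of maximum degree $r$.
Section~\ref{sec:conductance} shows that this power of $\log r$ is needed.

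\begin{restatable}{theorem}{thmcond}\label{thm:cond}
If $\hyp$, then no polynomial time algorithm always finds a set of conductance
$O\big(\sqrt{\phi_G}\,(\log 2r)^{1/2-\e}\big)$ in networks with unit vertex
capacities and maximum degree $r$.
\end{restatable}

Finally, in Section~\ref{sec:vc} a small change to the graph of
Theorem~\ref{thm:gap} matches the exponents of \cite{Kar09,ACMM05}.

\begin{restatable}{theorem}{thmvc}\label{thm:vc}
If $\hyp$, then vertex cover has no polynomial time
$\big(2-(\log n)^{-1/2+\e}\big)$-approximation. Moreover, odd cycle transversal
and Min 2CNF Deletion have no polynomial time
$(\log n)^{1/2-\e}$-approximation.
\end{restatable}

\begin{remark}
The same proofs exclude quasi-polynomial time algorithms. They exclude
randomized algorithms if ${\sf DTIME}$ is replaced by ${\sf BPTIME}$ in the
assumption. The lower bound for treewidth also holds for pathwidth and
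treedepth.
\end{remark}

\subsection{Discussion and Related Work}

\paragraph{Hardness of expansion problems.}
Building on Khot's quasi-random PCP \cite{Kho06}, Amb\"uhl, Mastrolilli and
Svensson \cite{AMS11} ruled out a PTAS for uniform sparsest cut under the
randomized form of our assumption. The Small-Set Expansion Hypothesis
\cite{RS10} excludes every constant factor for balanced separator \cite{RST12}
and for treewidth \cite{WAPL14}. Under that hypothesis Louis, Raghavendra and
Vempala \cite{LRV13} showed that $\sqrt{\opt\log r}$ is the right bound for
vertex expansion up to a constant. Theorem~\ref{thm:cond} is less sharp than
their result, but does not use the hypothesis.

Recently OpenAI \cite{OAI26a} proved that every constant factor is NP-hard for
uniform sparsest cut, and Bonnet \cite{Bon26} deduced the same for treewidth
and related parameters. To our knowledge these are the strongest earlier lower
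bounds. Gaps near $\sqrt{\log n}$ were known for specific semidefinite
relaxations \cite{FHL08,OAI26b}. The much larger hardness factors in
\cite{CK09} concern a different directed problem, with arbitrary demand pairs.

\paragraph{Vertex cover and deletion problems.}
Under the Unique Games Conjecture, vertex cover is hard to approximate within
any constant below $2$ \cite{KR08}, even in almost bipartite graphs
\cite{BK09}. NP-hardness is now known for every constant below $2$ for vertex
cover, and for every constant for Min-UnCut \cite{OAI26c,OAI26d}.
Theorem~\ref{thm:vc} determines the exponent of the second-order term for
vertex cover.

\paragraph{Techniques.}
We start with a bipartite graph in which either some $\delta$ fraction of the
left side has only a $\beta$ fraction of the right side as neighbors, or all
sets of comparable size have almost the whole right side as neighbors. A vertex
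of the new graph lists about $1/\delta$ left vertices, a $1/m$ fraction of them
marked idle, and about $m$ right vertices. Two lists are adjacent if every
non-idle entry of each is repeated in the other, or has a neighbor there. In
the first case there is a separator of density about $1/m+m\beta$. In the
second case any two large sets are joined by an edge. Taking
$m\approx\beta^{-1/2}$ gives a gap of about $\beta^{-1/2}$, with $\log n$ about
$1/\delta$. The exponent $1/2$ thus requires $\beta=\delta^{1-o(1)}$, which
\cite{KS16} does not supply. We obtain it by running the construction once with
constant parameters and taking a tensor power of the result.

Several ingredients have precedents. Tuples of length about $1/\delta$, labeled
by the entry that falls in a planted set and perturbed on a few coordinates,
come from \cite{RS10,RST12}. Combinations of many rare events also appear in
\cite{OAI26a}. Tolerating a bounded number of exceptional coordinates resembles
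the use of $t$-intersecting families in \cite{DGKR05}. Our soundness proof
tracks a product of two densities one coordinate at a time, in the style of
Frankl and R\"odl \cite{FR87}.

\paragraph{What remains open.}
We prove nothing for sparsest cut in undirected graphs with edge capacities. We
also leave a factor $(\log n)^{\e}$ between the upper and lower bounds. Our
assumption is stronger than ${\sf P}\neq{\sf NP}$ and is inherited from
\cite{KS16}. The steps we add take quasi-polynomial time.

\section{Preliminaries and Background}

We write $[m]=\{1,\dots,m\}$, and $\log$ is to base $2$. The \emph{density}
$\mu(S)$ of a set is its size divided by the size of its ambient set.
Expectations and norms refer to the uniform distribution.

\subsection{Bipartite expansion}

Let $B$ be a bipartite graph with left side $L$ and right side $R$. For
$T\subseteq L$, let $N(T)\subseteq R$ be its set of neighbors.

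\begin{definition}
$B$ is \emph{$(\delta,\beta)$-planted} if some $T\subseteq L$ has
$\mu(T)\ge\delta$ and $\mu(N(T))\le\beta$. It is a
\emph{$(\zeta,\xi)$-disperser} if every $T\subseteq L$ with $\mu(T)\ge\zeta$
has $\mu(N(T))\ge1-\xi$.
\end{definition}

The only hardness result we use is the main theorem of Khot and Saket. We state
it in terms of the reduction by which it is proved. Their $\beta$ and $\gamma$
are our $\delta$ and $\xi$.

\begin{theorem}[\cite{KS16}]\label{thm:ks}
For all constants $\tau,\xi,\alpha>0$ there is a deterministic algorithm that
maps a SAT instance of size $M$, in time $2^{O(M^\alpha)}$, to a bipartite
graph $B$ and a number $\delta\in(0,1]$ that is bounded below by a positive
constant depending on $\tau,\xi,\alpha$. If the instance is satisfiable then
$B$ is $(\delta,\xi)$-planted. Otherwise $B$ is a $(\tau\delta,\xi)$-disperser.
\end{theorem}

\subsection{Tensor products}

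The product $B\otimes B'$ has sides $L\times L'$ and $R\times R'$. It joins
$(x,x')$ to $(y,y')$ when both $xy$ and $x'y'$ are edges. For $\gamma=1$ the
next lemma is the familiar product property of Pl\"unnecke's magnification
ratio. The proof is in Appendix~\ref{sec:other}.

\begin{restatable}{lemma}{lemtensor}\label{lem:tensor}
Let $0<\gamma\le1$. Suppose that $\mu(N(T))\ge c\,\mu(T)^\gamma$ for all left
sets $T$ of $B$, and that the same holds in $B'$ with constant $c'$. Then it
holds in $B\otimes B'$ with constant $cc'$.
\end{restatable}

\section{From Bipartite Expansion to Vertex Separators}\label{sec:cover}

\subsection{The cover graph}

Fix a bipartite graph $B$ with sides $L,R$, an integer $m\ge2$, and numbers
$\delta\in(0,1]$ and $\eta\in(0,1/2]$. Put
\[
k=\left\lceil \frac{\ln m}{\delta}\right\rceil,\qquad
K=\left\lceil 6m\ln\frac2\eta\right\rceil .
\]
A \emph{letter} is an element of $\Sigma=L\times\{\pm1,\dots,\pm m\}$. We treat
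the letter $(u,c)$ as a copy of $u$, with the same neighbors in $R$. A
\emph{symbol} is a pair $(x,b)\in\Sigma\times[m]$. It is \emph{idle} if $b=m$
and \emph{active} otherwise.

\begin{definition}[Cover graph]
Let $\Omega=(\Sigma\times[m])^k\times R^K$, and write its elements as
\[
X=\big((x_1,b_1),\dots,(x_k,b_k);\ y_1,\dots,y_K\big).
\]
We say that $X'$ \emph{covers} $X$ if, for every position $i\in[k]$ at which
$X$ is active, either $x'_i=x_i$ or $x_i$ has a neighbor among
$y'_1,\dots,y'_K$. Two tuples, possibly equal, are \emph{compatible} if each
covers the other. The graph $\Gamma(B;\delta,m,\eta)$ has vertex set $\Omega$
and joins every two distinct compatible tuples.
\end{definition}

The goal of this section is the following proposition. Its two parts follow
from Lemmas~\ref{lem:complete} and~\ref{lem:sound}.

\begin{proposition}\label{prop:cover}
Let $\Gamma=\Gamma(B;\delta,m,\eta)$.
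\begin{enumerate}
\item If $B$ is $\big(\delta,\frac1{mK}\big)$-planted, then $\Gamma$ is
$\frac3m$-fragile.
\item If $B$ is a $\big(\frac{\eta^2}{24k},\frac{\eta^2}{9m}\big)$-disperser,
then $\Gamma$ is $\eta$-joined.
\end{enumerate}
\end{proposition}

\subsection{Finding a separator from a planted set}

Suppose that $B$ is $(\delta,1/(mK))$-planted, and let $T\subseteq\Sigma$
consist of all copies of the vertices of the planted set. Let $C$ be the set of
tuples $X$ for which at least one of the following holds:
\begin{itemize}
\item no $x_i$ lies in $T$;
\item $X$ is idle at the first position $i$ with $x_i\in T$;
\item some $y_j$ lies in $N(T)$.
\end{itemize}
For $X\notin C$, the \emph{key} of $X$ is $(i,x_i)$, where $i$ is the first
position with $x_i\in T$.

\begin{lemma}\label{lem:complete}
We have $\mu(C)\le3/m$. Compatible tuples outside $C$ have the same key, and
every component of $\Gamma-C$ has density at most $1/(2m)$.
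\end{lemma}

\begin{proof}
The three events have probability at most $e^{-\delta k}$, $1/m$ and
$K\mu(N(T))$ respectively. Each of these is at most $1/m$.

Let $X,X'\notin C$ be compatible, with keys $(i,x_i)$ and $(i',x'_{i'})$. The
tuple $X$ is active at $i$, and no $y'_j$ is a neighbor of $x_i\in T$. Hence
$x'_i=x_i$, and so $i'\le i$. By symmetry $i\le i'$, so the keys agree. The key
is therefore constant on each component of $\Gamma-C$. The tuples with a given
key have density at most $1/|\Sigma|\le1/(2m)$.
\end{proof}

\subsection{Finding an edge between two large sets}

We begin with an inequality for a single position. Call a pair of symbols
\emph{safe} if they are equal, or both are idle, or they have the same letter
and one of them is idle. A position that holds a safe pair meets both covering
conditions, whatever the $R$-coordinates are.

\begin{lemma}\label{lem:one}
For all $f,g:\Sigma\times[m]\to\mathbb{R}_{\ge0}$,
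\[
\E f\cdot\E g\ \le\ \max\Big\{\max_{(s,s')\text{ safe}}f(s)g(s'),\ \
\Big(1-\frac1m\Big)\max f\cdot\max g\Big\}.
\]
\end{lemma}

\begin{proof}
Let $p=1/m$ and let $Q$ be the right-hand side. We may assume that neither
function is identically zero. Put
\[
u=\max\Big\{\max_{s\text{ idle}}f(s),\ (1-p)\max f\Big\}>0,
\]
and define $u'$ from $g$ in the same way. Then $uu'\le Q$. Indeed, the product
of the two idle maxima is attained on a safe pair, and the other three products
are at most $(1-p)\max f\max g$. Dividing $f$ by $u$ and $g$ by $Q/u$, we may
assume that $Q=1$ and $u,u'\le1$. Thus $f$ and $g$ are at most $1$ on idle
symbols and at most $1/(1-p)$ everywhere.

For an active symbol $s$, let $\bar s$ be the idle symbol with the same letter,
and put
\[
h(s)=(1-p)\big(f(s)+g(s)\big)+p\big(f(\bar s)+g(\bar s)\big).
\]
The average of $h$ over active symbols is $\E f+\E g$. We claim that
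$h(s)\le2$. Let $F=\max\{f(s),f(\bar s)\}$ and $F'=\max\{g(s),g(\bar s)\}$. All
four pairs from $\{s,\bar s\}$ are safe, so $FF'\le1$. The claim is clear if
$F,F'\le1$. Otherwise, by symmetry, assume $1<F\le1/(1-p)$. Then
\[
h(s)\le(1-p)F+p+\frac1F=2+(F-1)\Big(1-p-\frac1F\Big)\le2 .
\]
Hence $\E f+\E g\le2$, and so $\E f\cdot\E g\le1=Q$.
\end{proof}

We now build a compatible pair one position at a time. By Lemma~\ref{lem:one},
either a safe choice preserves the product of the two conditional densities, or
an unrestricted choice increases it noticeably. The second case can occur only
a few times, and each occurrence uses one $R$-coordinate of each tuple.

\begin{lemma}\label{lem:sound}
Suppose that $B$ is a $(\zeta,\xi)$-disperser with $\zeta=\eta^2/(24k)$ and
$\xi=\eta^2/(9m)$. Let $A,A'\subseteq\Omega$ have density at least $\eta$. Then
there are compatible tuples $X\in A$ and $X'\in A'$. Moreover, their symbols
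agree at all but at most $K$ of the positions at which both are active.
\end{lemma}

\begin{proof}
We fix coordinates in $k$ rounds. After round $i$, each of $X,X'$ has its first
$i$ symbols and its first $j$ $R$-coordinates fixed, for some common $j\le K$.
Let $a$ be the fraction of completions of $X$ that lie in $A$, and define $a'$
likewise. We maintain three conditions.
\begin{enumerate}
\item[(i)] The fixed coordinates already satisfy both covering conditions at
positions $1,\dots,i$.
\item[(ii)] All but at most $j$ of these positions hold safe pairs.
\item[(iii)] $aa'\ge\eta^2\big(1-\frac1{2k}\big)^i\big(1+\frac1{2m}\big)^j$.
\end{enumerate}
They hold for $i=j=0$. Suppose that they hold for some $i<k$, and put
$\rho=\eta^2/2$. We have $(1-\frac1{2k})^k\ge\frac12$ and
$1+\frac1{2m}\ge e^{1/(3m)}$. Since $a,a'\le1$, condition (iii) gives
$a,a'\ge\rho$ and $j\le3m\ln(1/\rho)<K$. In particular, the $(j+1)$st
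$R$-coordinate is still available.

\medskip\noindent\emph{Truncation.}
Let $f_0(s)\in[0,1]$ be the value that $a$ takes if the next symbol of $X$ is
set to $s$, so that $\E f_0=a$. Let $\theta$ be the largest number for which
$S=\{s:f_0(s)\ge\theta\}$ has density at least $3\zeta$, and let
$f=\min\{f_0,\theta\}$. Then $\max f=\theta$. The set $\{f_0>\theta\}$ has
density less than $3\zeta=\rho/(4k)$, so $\E f\ge a(1-\frac1{4k})$. Define
$g_0,\theta',S',g$ from $X'$ and $A'$ in the same way. Then
\begin{equation}\label{eq:trunc}
\E f\cdot\E g\ \ge\ aa'\Big(1-\frac1{2k}\Big)\ \ge\ \rho ,
\end{equation}
where the last step uses (iii) and $i+1\le k$. By Lemma~\ref{lem:one}, one of
two cases holds.

\medskip\noindent\emph{Case 1: some safe pair has $f(s)g(s')\ge\E f\cdot\E g$.}
Put $s$ and $s'$ at position $i+1$ and leave $j$ unchanged. Conditions (i) and
(ii) persist. Condition (iii) follows from \eqref{eq:trunc}, because $f_0\ge f$
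and $g_0\ge g$.

\medskip\noindent\emph{Case 2: $(1-\frac1m)\theta\theta'\ge\E f\cdot\E g$.}
By \eqref{eq:trunc} we have $\theta,\theta'\ge\rho$. For $s\in S$, let $W(s)$
be the set of $y\in R$ such that setting the next symbol of $X$ to $s$ and
$y_{j+1}$ to $y$ makes $a$ at least $(1-\frac1{4m})\theta$. Averaging over $y$
gives
\[
\theta\le f_0(s)\le\mu(W(s))+\Big(1-\frac1{4m}\Big)\theta,
\qquad\text{so}\qquad
\mu(W(s))\ge\frac{\rho}{4m}>\xi .
\]
Since $B$ is a disperser, the left vertices with no neighbor in $W(s)$ have
density less than $\zeta$. The same bound holds for the symbols whose letter
has no neighbor in $W(s)$. These symbols therefore make up less than a third of
$S'$. Define $W'(s')$ for $s'\in S'$ symmetrically.

By a union bound over a uniform pair in $S\times S'$, there is a pair $(s,s')$
such that the letter of $s'$ has a neighbor $y\in W(s)$ and the letter of $s$
has a neighbor $y'\in W'(s')$. Put $s$ and $s'$ at position $i+1$, set
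$y_{j+1}=y$ and $y'_{j+1}=y'$, and increase $j$ by one. Conditions (i) and (ii)
persist. The new value of $aa'$ is at least
\[
\Big(1-\frac1{4m}\Big)^2\theta\theta'
\ \ge\ \frac{1-\frac1{2m}}{1-\frac1m}\,\E f\cdot\E g
\ \ge\ \Big(1+\frac1{2m}\Big)\E f\cdot\E g ,
\]
so (iii) follows from \eqref{eq:trunc}.

\medskip
After $k$ rounds we have $aa'>0$, so the partial tuples extend to some $X\in A$
and $X'\in A'$. These are compatible by (i). A safe pair of active symbols
consists of equal symbols, so (ii) gives the last assertion.
\end{proof}

\section{Amplifying the Gap}\label{sec:amplify}

This section proves Theorem~\ref{thm:gap}.
\thmgap*

We fix the following constants, which depend only on $\e$:
\[
\gamma=\frac{\e}{10},\qquad
m_0=\Big\lceil\frac{14}{2^\gamma-1}\Big\rceil,\qquad
\eta_0=m_0^{-1/\gamma}.
\]

\subsection{A constant gap}

\begin{lemma}\label{lem:constant}
For every $\alpha>0$, a SAT instance of size $M$ can be mapped in deterministic
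time $2^{O(M^\alpha)}$ to a graph $H$ that is $(3/m_0)$-fragile if the instance
is satisfiable, and $\eta_0$-joined otherwise.
\end{lemma}

\begin{proof}
Let $K_0=\lceil6m_0\ln(2/\eta_0)\rceil$. Apply Theorem~\ref{thm:ks} with
\[
\tau=\frac{\eta_0^2}{24(1+\ln m_0)},\qquad
\xi=\min\Big\{\frac1{m_0K_0},\ \frac{\eta_0^2}{9m_0}\Big\}
\]
to obtain $B_0$ and $\delta_0$. Let $H=\Gamma(B_0;\delta_0,m_0,\eta_0)$. The
number of positions is
$k_0=\lceil(\ln m_0)/\delta_0\rceil\le(1+\ln m_0)/\delta_0$, so
$\tau\delta_0\le\eta_0^2/(24k_0)$. Both conclusions now follow from
Proposition~\ref{prop:cover}. Since $k_0$, $K_0$ and $m_0$ are bounded by
constants, $H$ can be built in time polynomial in the size of $B_0$.
\end{proof}

\subsection{A planted set with very few neighbors}

\begin{lemma}\label{lem:power}
Let $H$ be a graph and let $\ell\ge\log(m_0|V(H)|)$. Let $t$ be an integer that
is large enough in terms of $\gamma$, and put $\delta=2^{-t}$. In time
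polynomial in its size, we can build a bipartite graph $B$ with sides $L,R$
such that $\log|L|\le t\ell$, $\log|R|\le2\delta^{-4\gamma}t\ell$, and the
following hold.
\begin{enumerate}
\item If $H$ is $(3/m_0)$-fragile, then $B$ is
$(\delta,2\delta^{1-5\gamma})$-planted.
\item If $H$ is $\eta_0$-joined, then $B$ is a $(\delta^2,\delta^2)$-disperser.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_1$ have left side $V(H)$ and right side $V(H)\times[m_0]$. Join $u$ to
$(v,b)$ if $u=v$, or $uv\in E(H)$, or $b=m_0$. Let $B_2=B_1^{\otimes t}$ and
$q=\lceil\delta^{-4\gamma}\rceil$. The graph $B$ has the same left side as
$B_2$. Its right vertices are the $q$-tuples of right vertices of $B_2$, and a
tuple is joined to the neighbors of all its entries. The size bounds are
immediate.

Suppose that $H$ is $(3/m_0)$-fragile, with separator $C$. Adding components of
$H-C$ one at a time, we find a union $T$ of components with
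$\frac12\le\mu(T)\le\frac12+\frac3{m_0}$. All neighbors of $T$ in $H$ lie in
$T\cup C$. Hence in $B_1$,
\[
\mu(N(T))\le\frac12+\frac7{m_0}\le2^{\gamma-1}.
\]
The set $T^t$ has density at least $\delta$. Its neighborhood has density at
most $\delta^{1-\gamma}$ in $B_2$, and hence at most
$q\delta^{1-\gamma}\le2\delta^{1-5\gamma}$ in $B$.

Now suppose that $H$ is $\eta_0$-joined. We claim that every left set $T$ of
$B_1$ satisfies $\mu(N(T))\ge2^{-\gamma}\mu(T)^\gamma$. If $\mu(T)\ge\eta_0$,
the vertices of $H$ that are neither in $T$ nor adjacent to it have density
less than $\eta_0$. Therefore
\[
\mu(N(T))\ge1-\eta_0\ge1-\frac1{m_0}\ge\Big(1+\frac{14}{m_0}\Big)^{-1}
\ge2^{-\gamma}.
\]
If $0<\mu(T)<\eta_0$, the right vertices with $b=m_0$ give
$\mu(N(T))\ge1/m_0=\eta_0^\gamma\ge\mu(T)^\gamma$. This proves the claim.

By Lemma~\ref{lem:tensor}, a left set $T$ of density at least $\delta^2$ has a
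neighborhood of density at least
$\delta^\gamma\mu(T)^\gamma\ge\delta^{3\gamma}$ in $B_2$. Its non-neighbors in
$B$ thus have density at most
$(1-\delta^{3\gamma})^q\le\exp(-\delta^{-\gamma})$. This is at most $\delta^2$
for large $t$.
\end{proof}

\subsection{The final graph}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Take $H$ from Lemma~\ref{lem:constant} with $\alpha=\lambda\gamma/2$. For a
sufficiently large constant $\ell_0$, set
\[
\ell=\max\{\ell_0,\log(m_0|V(H)|)\},\quad
t=\Big\lceil\frac{\log\ell}{\gamma}\Big\rceil,\quad
\delta=2^{-t},\quad
m=\big\lfloor\delta^{-1/2+3\gamma}\big\rfloor,\quad
\eta=\frac1m .
\]
Thus $\ell\le\delta^{-\gamma}$ and $1/\delta\le2\ell^{1/\gamma}$. Increasing
$\ell_0$ makes $\delta$ smaller than any given constant, and we use this
freely. Take $B$ from Lemma~\ref{lem:power} and output
$G=\Gamma(B;\delta,m,\eta)$. Here $k=O(t/\delta)$ and $K=O(mt)$.

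We have
\[
mK\cdot2\delta^{1-5\gamma}=O(t\delta^{\gamma})\le1,\qquad
\frac{\eta^2}{24k}=\Omega\Big(\frac{\delta^{2-6\gamma}}{t}\Big)\ge\delta^2,
\qquad
\frac{\eta^2}{9m}\ge\frac{\delta^{3/2}}9\ge\delta^2 .
\]
So Lemma~\ref{lem:power} supplies the hypotheses of
Proposition~\ref{prop:cover}. The graph $G$ is $(3/m)$-fragile if the SAT
instance is satisfiable, and $(1/m)$-joined otherwise.

It remains to estimate $n=|\Omega|$. We have
\begin{equation}\label{eq:sizes}
\log(km|\Sigma|)=O(t\ell),\qquad
K\log|R|=O\big(t^2\ell\,\delta^{-1/2-\gamma}\big).
\end{equation}
Therefore $\log(mn)=O(t^2\ell/\delta)\le\delta^{-1-2\gamma}$. Since
$(1+2\gamma)(\frac12-\e)\le\frac12-9\gamma$,
\begin{equation}\label{eq:gap}
\big(\log(mn)\big)^{1/2-\e}\le\delta^{-1/2+9\gamma}\le m/3 .
\end{equation}
In particular $3/m\le\sigma$, which gives both properties of $G$. Finally,
$\log n\le\delta^{-2}\le4\ell^{2/\gamma}=O(M^\lambda)$, and $G$ is built from
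$H$ in time polynomial in $n$.
\end{proof}

Since $n\ge m$, we may assume from now on that $n$ exceeds any given constant.

\section{Sparsest Cut, Vertex Separators and Treewidth}\label{sec:cuts}

\thmcuts*

\begin{proof}
Let $G$ be the graph of Theorem~\ref{thm:gap}. For each problem we give an
instance of size polynomial in $n$ whose optimum differs by a factor
$\Omega(1/\sigma)$ between the two cases. This suffices. If
Theorem~\ref{thm:gap} is run with $\e/2$ in place of $\e$, the gap exceeds the
assumed approximation ratio, and SAT is decided in time $2^{O(M^\lambda)}$ for
every $\lambda>0$.

\medskip\noindent\emph{Separators and treewidth.}
A $\sigma$-fragile graph has a balanced separator $C$ of size at most
$\sigma n$. Eliminating $C$ first and then each component shows that its
treedepth is at most $2\sigma n$. The same bound follows for pathwidth and
treewidth.

Let $G$ be $\sigma$-joined, and suppose that all components of $G-Z$ have at
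most $0.9n$ vertices. If one component has at least $\sigma n$ vertices, then
the others have fewer than $\sigma n$ in total, so $|Z|>(0.1-\sigma)n$. If none
has, then $n-|Z|<3\sigma n$, since otherwise the components could be split into
two groups of at least $\sigma n$ vertices each. In both cases $|Z|=\Omega(n)$.
A graph of treewidth $w$ has a balanced separator of size at most $w+1$
\cite{RS86}, so the treewidth is also $\Omega(n)$.

\medskip
For the other problems, add to $G$ a set $U$ of $\lceil\sigma n\rceil$ vertices
adjacent to all other vertices. Call the result $G^+=(V,E)$. If $G$ is
$\sigma$-fragile, choose a union $S_0$ of components of $G-C$ with
$n/3\le|S_0|\le n/2$. Its outside neighbors lie in $C\cup U$, which has size at
most $3\sigma n$. If $G$ is $\sigma$-joined, then every partition $(P,Z,P')$ of
$V$ with no edge between $P$ and $P'$ satisfies
\begin{equation}\label{eq:sep}
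|Z|\ge\min\{|P|,|P'|\}.
\end{equation}
Indeed, if $P$ and $P'$ are nonempty then $U\subseteq Z$, and one of $P,P'$ has
fewer than $\sigma n$ vertices.

Write $\psi(S)=\cut(S)/\min\{|S|,|\overline S|\}$. This is within a factor $2$
of the sparsity of $S$ times the number of vertices, so a gap for $\psi$ gives
a gap for sparsest cut.

\medskip\noindent\emph{Unit vertex capacities and vertex expansion.}
In $G^+$ volume equals cardinality, so $\psi$ is the conductance. In the
fragile case, the conductance and the vertex expansion of $S_0$ are at most
$9\sigma$. In the joined case, let $Z$ cover the edges leaving a set $S$.
Applying \eqref{eq:sep} with $P=S\setminus Z$ and $P'=\overline S\setminus Z$
gives $|Z|\ge\frac12\min\{|S|,|\overline S|\}$. So the conductance is at least
$1/2$. Taking $Z=N(S)\setminus S$ gives the same bound for vertex expansion.

\medskip\noindent\emph{Hypergraphs.}
Let $q=|V|^2$. Create $q$ nodes for each $v\in V$ and one node for each edge of
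$G^+$. The hyperedge $e_v$ consists of the $q$ nodes of $v$ and the nodes of
the edges at $v$. In the fragile case, $S=\bigcup_{v\in S_0}e_v$ cuts only
hyperedges $e_v$ with $v\in C\cup U$, so $\psi(S)\le9\sigma/q$.

In the joined case, take any nonempty proper set $S$ of nodes. Let
$P=\{v:e_v\subseteq S\}$ and $P'=\{v:e_v\cap S=\emptyset\}$, and let $Z$ be the
rest of $V$. No edge joins $P$ to $P'$, and $\cut(S)=|Z|\ge1$ because $G^+$ is
connected. By \eqref{eq:sep},
\[
\min\{|S|,|\overline S|\}\le q\big(\min\{|P|,|P'|\}+|Z|\big)+|E|\le3q|Z| .
\]
Hence $\psi(S)\ge1/(3q)$.

\medskip\noindent\emph{Directed graphs.}
Replace each $v\in V$ by an arc $v^-\to v^+$ of capacity $1$. Add a heavy arc
$u^+\to v^-$ of capacity $|V|$ whenever $u=v$ or $uv\in E$. In the fragile
case, let $S$ contain both copies of each vertex of $S_0$, and $v^-$ for each
$v\in C\cup U$. Then $\psi(S)=O(\sigma)$.

In the joined case, $\psi(S)\ge1$ if a heavy arc leaves $S$. Otherwise let
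$P=\{v:v^+\in S\}$ and $P'=\{v:v^-\notin S\}$. These sets are disjoint and no
edge joins them. The remaining vertices form a set $Z$ with $\cut(S)=|Z|$.
Since $|S|=2|P|+|Z|$ and $|\overline S|=2|P'|+|Z|$, inequality \eqref{eq:sep}
gives $\psi(S)\ge1/3$.
\end{proof}

\section{Conductance and the Maximum Degree}\label{sec:conductance}

\thmcond*

\begin{proof}
We use the graph $G$ and the parameters of Section~\ref{sec:final}. Let
$D=\lceil20k/m\rceil+K=O(t\delta^{-1/2-3\gamma})$. Let $G'$ be the spanning
subgraph that keeps an edge only if its ends have different symbols in at most
$D$ positions. Its maximum degree $r$ is at most $(km|\Sigma|)^D|R|^K$. By
\eqref{eq:sizes} and $\ell\le\delta^{-\gamma}$,
\[
\log2r\le\delta^{-1/2-5\gamma}.
\]

In the satisfiable case $G'$ is still $(3/m)$-fragile. In the unsatisfiable
case it is $(1/5)$-joined. To see this, take two disjoint sets of density at
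least $1/5$ and discard the tuples with more than $10k/m$ idle positions. By
Markov's inequality, both sets keep density at least $1/10\ge\eta$.
Lemma~\ref{lem:sound} then gives a compatible pair whose symbols differ in at
most $D$ positions.

Given an algorithm as in the theorem, we distinguish the two cases as follows.
Start with $W=V(G')$ and repeat the following while $|W|>3n/4$.
\begin{enumerate}
\item If $G'[W]$ has an isolated vertex $v$, let $S=\{v\}$. Otherwise run the
algorithm on $G'[W]$ and let $S$ be the smaller side of its cut.
\item Compute a minimum vertex cover $Z$ of the bipartite graph of edges
between $S$ and $W\setminus S$. If $|Z|>|S|/100$, reject. Otherwise delete
$S\cup Z$ from $W$.
\end{enumerate}
Accept if the loop ends without rejecting.

In the satisfiable case, $G'[W]-C$ always has a union of components of size
between $n/4$ and $3n/8$. So $G'[W]$ has conductance at most $12/m$ whenever
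the algorithm is called. The set it returns has conductance
\[
O\big(\delta^{1/4-3\gamma/2}\cdot\delta^{-(1/2+5\gamma)(1/2-\e)}\big)
=O\big(\delta^{\e/2-4\gamma}\big)=O(\delta^\gamma)\le\frac1{100},
\]
and the procedure accepts.

Conversely, suppose that it accepts. A round deletes at most $0.505|W|$
vertices, so the final $W$ has more than $n/3$ vertices. The union of the sets
$S\setminus Z$ over all rounds has at least
$\frac{0.99}{1.01}\cdot\frac n4>\frac n5$ vertices and has no edge to the final
$W$. So $G'$ is not $(1/5)$-joined, and the instance is satisfiable. SAT is
thus decided in time $2^{O(M^\lambda)}$ for every $\lambda>0$.
\end{proof}

\section{Vertex Cover, Odd Cycle Transversal and Min 2CNF Deletion}
\label{sec:vc}

\thmvc*

\begin{proof}
We again use the objects of Section~\ref{sec:final}. The \emph{sign} of a
letter $(u,c)$ is the sign of $c$. Let $-X$ be obtained from $X$ by replacing
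each letter $(u,c)$ with $(u,-c)$. This involution preserves compatibility.
Write $X\bowtie X'$ if $X$ is compatible with $-X'$. The relation is symmetric,
and $X\bowtie X$ is possible.

Let $\tilde G$ be the simple graph on $\Omega\times[m]$ in which distinct
vertices $(X,b)$ and $(X',b')$ are adjacent when $X\bowtie X'$. It has
$\tilde n=mn$ vertices. Put $\tilde\sigma=(\log\tilde n)^{-1/2+\e}$, so that
$3/m\le\tilde\sigma$ by \eqref{eq:gap}.

In the satisfiable case, the set $C$ of Lemma~\ref{lem:complete} is invariant
under negation, and negation flips the sign of the letter in the key. Color
$(X,b)$, for $X\notin C$, by this sign. By Lemma~\ref{lem:complete}, adjacent
colored vertices get different colors. So $\tilde G$ has an odd cycle
transversal of size at most $\tilde\sigma\tilde n$. Adding the smaller color
class gives a vertex cover of size at most $(1+\tilde\sigma)\tilde n/2$.

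In the unsatisfiable case, let $I$ be an independent set. A tuple with
$X\bowtie X$ contributes at most one vertex to $I$. Let $A$ be the set of the
other tuples that occur in $I$. No member of $A$ is compatible with a member of
$-A$, so $\mu(A)<\eta=1/m$ by Lemma~\ref{lem:sound}. Hence
$\mu(I)<2/m\le\tilde\sigma$. Every vertex cover therefore has at least
$(1-\tilde\sigma)\tilde n$ vertices, and every odd cycle transversal has at
least $(1-2\tilde\sigma)\tilde n$.

The resulting gaps are at least $2-4\tilde\sigma$ for vertex cover and
$\Omega(1/\tilde\sigma)$ for odd cycle transversal. For Min 2CNF Deletion, take
variables $p_v,q_v$ and a clause $p_v\vee q_v$ for each vertex $v$. For each
edge $uv$, add $\tilde n$ copies of each of $\neg p_u\vee\neg p_v$ and
$\neg q_u\vee\neg q_v$. The optimum equals the minimum size of an odd cycle
transversal. Running the construction with $\e/2$ in place of $\e$ absorbs the
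constants and completes the proof.
\end{proof}

\begin{thebibliography}{WAPL14}

\bibitem[ACMM05]{ACMM05} A.~Agarwal, M.~Charikar, K.~Makarychev and
Y.~Makarychev. $O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min
2CNF Deletion, and directed cut problems. \emph{STOC}, 2005.

\bibitem[AMS11]{AMS11} C.~Amb\"uhl, M.~Mastrolilli and O.~Svensson.
Inapproximability results for maximum edge biclique, minimum linear
arrangement, and sparsest cut. \emph{SIAM J. Comput.}, 2011.

\bibitem[ARV09]{ARV09} S.~Arora, S.~Rao and U.~Vazirani. Expander flows,
geometric embeddings and graph partitioning. \emph{J. ACM}, 2009.

\bibitem[BK09]{BK09} N.~Bansal and S.~Khot. Optimal long code test with one
free bit. \emph{FOCS}, 2009.

\bibitem[Bon26]{Bon26} \'E.~Bonnet. Constant-factor hardness of treewidth and
related parameters. arXiv:2612.04558, 2026.

\bibitem[CK09]{CK09} J.~Chuzhoy and S.~Khanna. Polynomial flow-cut gaps and
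hardness of directed cut problems. \emph{J. ACM}, 2009.

\bibitem[CKRV15]{CKRV15} C.~Chekuri, S.~Kannan, A.~Raja and P.~Viswanath.
Multicommodity flows and cuts in polymatroidal networks. \emph{SIAM J.
Comput.}, 2015.

\bibitem[CL24]{CL24} C.~Chekuri and A.~Louis. On sparsest cut and conductance
in directed polymatroidal networks. arXiv preprint, October 2024.

\bibitem[COT23]{COT23} A.~Chen, L.~Orecchia and E.~Tani. Submodular hypergraph
partitioning: metric relaxations and fast algorithms via an improved
cut-matching game. arXiv:2301.08920, 2023.

\bibitem[DGKR05]{DGKR05} I.~Dinur, V.~Guruswami, S.~Khot and O.~Regev. A new
multilayered PCP and the hardness of hypergraph vertex cover. \emph{SIAM J.
Comput.}, 2005.

\bibitem[FHL08]{FHL08} U.~Feige, M.~Hajiaghayi and J.~R. Lee. Improved
approximation algorithms for minimum weight vertex separators. \emph{SIAM J.
Comput.}, 2008.

\bibitem[FR87]{FR87} P.~Frankl and V.~R\"odl. Forbidden intersections.
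\emph{Trans. Amer. Math. Soc.}, 1987.

\bibitem[Kar09]{Kar09} G.~Karakostas. A better approximation ratio for the
vertex cover problem. \emph{ACM Trans. Algorithms}, 2009.

\bibitem[Kho06]{Kho06} S.~Khot. Ruling out PTAS for graph min-bisection, dense
$k$-subgraph, and bipartite clique. \emph{SIAM J. Comput.}, 2006.

\bibitem[KR08]{KR08} S.~Khot and O.~Regev. Vertex cover might be hard to
approximate to within $2-\e$. \emph{J. Comput. Syst. Sci.}, 2008.

\bibitem[KS16]{KS16} S.~Khot and R.~Saket. Hardness of bipartite expansion.
\emph{ESA}, LIPIcs 57, 55:1--55:17, 2016.

\bibitem[LM16]{LM16} A.~Louis and Y.~Makarychev. Approximation algorithms for
hypergraph small-set expansion and small-set vertex expansion. \emph{Theory of
Computing}, 2016.

\bibitem[LRV13]{LRV13} A.~Louis, P.~Raghavendra and S.~Vempala. The complexity
of approximating vertex expansion. \emph{FOCS}, 2013.

\bibitem[Ope26a]{OAI26a} OpenAI. Constant-factor hardness of uniform sparsest
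cut. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[Ope26b]{OAI26b} OpenAI. Near-square-root logarithmic integrality gaps
for uniform sparsest cut. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[Ope26c]{OAI26c} OpenAI. The factor-two hardness threshold for vertex
cover. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[Ope26d]{OAI26d} OpenAI. Constant-factor hardness of Min-UnCut.
Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[RS86]{RS86} N.~Robertson and P.~D. Seymour. Graph minors. II.
Algorithmic aspects of tree-width. \emph{J. Algorithms}, 1986.

\bibitem[RS10]{RS10} P.~Raghavendra and D.~Steurer. Graph expansion and the
unique games conjecture. \emph{STOC}, 2010.

\bibitem[RST12]{RST12} P.~Raghavendra, D.~Steurer and M.~Tulsiani. Reductions
between expansion problems. \emph{CCC}, 2012.

\bibitem[WAPL14]{WAPL14} Y.~Wu, P.~Austrin, T.~Pitassi and D.~Liu.
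Inapproximability of treewidth and related problems. \emph{J. Artif. Intell.
Res.}, 2014.

\end{thebibliography}

\appendix

\section{Other Proofs}\label{sec:other}

\subsection{Proof of Lemma~\ref{lem:tensor}}

\lemtensor*

\begin{proof}
Let $T\subseteq L\times L'$. For $x\in L$, put $T_x=\{x':(x,x')\in T\}$ and
$h(x)=\mu(T_x)^\gamma$. For $y\in R$, let $h^*(y)$ be the maximum of $h$ over
the neighbors of $y$, or $0$ if $y$ has none.

The set $\{y':(y,y')\in N(T)\}$ contains $N(T_x)$ for every neighbor $x$ of
$y$, so it has density at least $c'h^*(y)$. Also $\{h^*>u\}=N(\{h>u\})$ for
every $u\ge0$. Therefore
\[
\mu(N(T))\ \ge\ c'\,\E h^*
\ =\ c'\int_0^1\mu\big(N(\{h>u\})\big)\,du
\ \ge\ cc'\int_0^1\mu(\{h>u\})^\gamma\,du .
\]
The last integrand is $\|\mathbf 1_{\{h>u\}}\|_{1/\gamma}$, and
$h=\int_0^1\mathbf 1_{\{h>u\}}\,du$. Since $1/\gamma\ge1$, Minkowski's
inequality shows that the integral is at least
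$\|h\|_{1/\gamma}=\big(\E_x\,\mu(T_x)\big)^\gamma=\mu(T)^\gamma$.
\end{proof}

\end{document}
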